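\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\begin{document}
\title{The fully nonlinear Yamabe problem without local conformal flatness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A. Li and Y.Y. Li \cite{LL2,LL3} proved existence and compactness of solutions
to a fully nonlinear Yamabe problem on locally conformally flat manifolds.
We remove the flatness hypothesis in all dimensions $n\le24$. This is exactly
the range in which their theorem is true without it. In higher dimensions we
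obtain the same conclusion for an open dense set of metrics, and for all
metrics under conditions on the equation. No variational structure is assumed.

Throughout, $(M,g)$ is a smooth closed connected Riemannian manifold of
dimension $n\ge3$, with Weyl tensor $W_g$ and Schouten tensor
$A_g=\frac1{n-2}\big(Ric_g-\frac{R_g}{2(n-1)}g\big)$. We write $\lambda(A_g)$
for the eigenvalues of $g^{-1}A_g$ and $\mathring A_g$ for the trace-free part
of $A_g$. Let $\sigma_k$ be the $k$-th elementary symmetric function,
$\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$ and ${\bf e}=(1,\dots,1)$.
The hypotheses on $(f,\Gamma)$ are those of \cite{LL2}:
\begin{gather}
\Gamma\subset\R^n\text{ is an open convex symmetric cone},\qquad
\Gamma_n\subset\Gamma\subset\Gamma_1,\label{h1}\\
f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)\text{ is concave and symmetric},
\qquad f|_{\partial\Gamma}=0,\label{h2}\\
f_{\lambda_i}(\lambda)>0\quad\text{and}\quad\lim_{s\to\infty}f(s\lambda)=\infty
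\qquad\text{for }\lambda\in\Gamma,\ 1\le i\le n.\label{h3}
\end{gather}
The level set $\{f=1\}$ is also a level set of a function which satisfies
(\ref{h2}), (\ref{h3}) and is homogeneous of degree one \cite{LL3}. Multiplying
solutions by a constant, we therefore assume that $f$ is homogeneous of degree
one and $f({\bf e})=n$. Concavity then gives $f\le\sigma_1$. Define
$\mu_\Gamma\in[0,n-1]$, as in \cite{LN1,LN2}, and $\kappa_f\ge0$ by
\[
(-\mu_\Gamma,1,\dots,1)\in\partial\Gamma,\qquad
f(\tfrac12{\bf e}+\xi)=\frac n2-\frac{\kappa_f}{n-1}|\xi|^2+O(|\xi|^3)
\quad\text{for }\xi\perp{\bf e}.
\]

\begin{thm}\label{t1}
Let $(f,\Gamma)$ satisfy (\ref{h1})--(\ref{h3}), and let
$\lambda(A_g)\in\Gamma$ on $M$. Assume one of the following:
\begin{itemize}
\item[(a)] $n\le24$;
\item[(b)] $n\le26$ and $\kappa_f\ge1$;
\item[(c)] $n(\mu_\Gamma-1)<8(\mu_\Gamma+1)$;
\item[(d)] $|W_g|+|\nabla W_g|>0$ on $M$.
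\end{itemize}
Then there is a smooth metric $\hat g=u^{\frac4{n-2}}g$ with
\begin{equation}\label{eq}
f(\lambda(A_{\hat g}))=1,\quad\lambda(A_{\hat g})\in\Gamma\qquad\text{on }M.
\end{equation}
Unless $(M,g)$ is conformally diffeomorphic to the round sphere, every smooth
positive solution of (\ref{eq}) satisfies
$\|u\|_{C^m}+\|u^{-1}\|_{C^m}\le C(M,g,f,\Gamma,m)$ for every $m$.
\end{thm}

For $(\sigma_k^{1/k},\Gamma_k)$ we have $\mu_\Gamma=\frac{n-k}k$ and
$\kappa_f=k-1$. This gives

\begin{cor}
Let $2\le k\le n$ and $\lambda(A_g)\in\Gamma_k$. The $\sigma_k$-Yamabe problem
is solvable if $n\le26$, or $n\le2k+7$, or (d) holds. In these cases its
solution set is compact, except in the conformal class of the round sphere.
\end{cor}

\begin{rem}
Neither dimension bound can be raised. Compactness fails for $\sigma_1$ in every
dimension $n\ge25$ (Brendle \cite{B}, Brendle and Marques \cite{BM}), and for
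$\sigma_2$ in every dimension $n\ge27$ (Deng, Lu and Wei \cite{DLW}). For
$n\ge4$, condition (d) holds on an open dense set of metrics, by transversality.
\end{rem}

\begin{rem}
Existence alone is conjectured in \cite{LL3} for all $n$. We do not settle that
conjecture when all of (a)--(d) fail.
\end{rem}

For $\sigma_1$, existence is the theorem of Yamabe, Trudinger, Aubin and Schoen.
Compactness for $n\le24$ is due to Khuri, Marques and Schoen \cite{KMS}, after
work of Schoen \cite{S}, Li and Zhang \cite{LZ}, Marques \cite{Ma} and others.
Condition (d) comes from \cite{LZ}. For $\sigma_k$ on locally conformally flat
manifolds see \cite{LL1} and Guan and Wang \cite{GW2}. On general manifolds,
existence for $k=2$ was proved by Chang, Gursky and Yang \cite{CGY} ($n=4$),
Ge and Wang \cite{GeW} ($n>8$), and Sheng, Trudinger and Wang \cite{STW}.
The case $k>\frac n2$ is due to Gursky and Viaclovsky \cite{GV}; for
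$k=\frac n2$ see \cite{TW,LN2}. The closest result for general $f$ is that of
Li and Nguyen \cite{LN2}, who proved the conclusion of Theorem \ref{t1} for
$\mu_\Gamma\le1$, where admissible metrics have nonnegative Ricci curvature.
For $3\le k<\frac n2$ the equation is variational only on locally conformally
flat manifolds \cite{BG}. To our knowledge, existence on general manifolds was
open for every such pair $(n,k)$, and compactness was open for
$2\le k<\frac n2$, $n\le26$.

From \cite{KMS} we take the plan of proving vanishing of the Weyl tensor by
means of a Pohozaev quadratic form, and then using the positive mass theorem.
From \cite{LL1,LN2} we take the degree argument. The inequality $f\le\sigma_1$
was used in \cite{STW} to construct test functions. Here it makes every solution
a supersolution of the Yamabe equation, so that everything outside the highest
bubble acts on that bubble with one sign. As a result we never need to show that
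blow-up points are isolated or simple, and we linearize $f$ only near ${\bf e}$.

We use the four known results below. Put
\[
p=\tfrac{n+2}{n-2},\quad c_n=\tfrac{n(n-2)}4,\quad\tau_0=\tfrac2{n-2},\quad
U(y)=\Big(\frac2{1+|y|^2}\Big)^{\frac{n-2}2},\quad
\theta=\frac{|y|^2-1}{|y|^2+1},\quad Z=\theta U.
\]
Then $-\Delta U=c_nU^p$, $-\Delta Z=c_npU^{p-1}Z$, and $dv_0=U^{p+1}dy$ is the
round volume form. Let $\mathcal H_d$ be the space of symmetric matrix valued
polynomials $H$ on $\R^n$ of degree at most $d$ with $\tr H=0$ and $H(y)y=0$.
They have no terms of degree $0$ or $1$. For $0\le\tau\le\tau_0$ consider
\begin{equation}\label{sub}
f\big(\lambda(A_{u^{4/(n-2)}g})\big)=\tfrac n2u^{-\tau},\qquad
\lambda(A_{u^{4/(n-2)}g})\in\Gamma.
\end{equation}
Let $f_t(\lambda)=f\big(t\lambda+\frac{1-t}n\sigma_1(\lambda){\bf e}\big)$,
$0\le t\le1$, on the cone where the argument lies in $\Gamma$.

\begin{itemize}
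\item[(A)] (\cite{C}; see also \cite{GW1,LL1,L2}.) An upper bound for a solution
of (\ref{sub}) on a ball bounds $|\nabla\log u|+|\nabla^2\log u|$ on smaller
balls. The bound is uniform in $\tau$, over the family $f_t$, and over smoothly
bounded families of metrics. Where $u$ is also bounded below, the Evans--Krylov
and Schauder theories bound all derivatives.
\item[(B)] (\cite[Theorem 1.3]{LL3}.) On Euclidean $\R^n$, (\ref{sub}) has no
positive solution if $\tau>0$. If $\tau=0$, the solutions are the translates and
rescalings of $U$.
\item[(C)] (Positive mass theorem; see \cite{LP}, and \cite{SY,BW} for all
dimensions.) A complete scalar flat manifold which is asymptotically flat of
order greater than $\frac{n-2}2$ has positive mass unless it is Euclidean space.
\item[(D)] (\cite{KMS}.) Let $n\le24$. Theorem \ref{t1} holds for $f=\sigma_1$.
Moreover, if $d<\frac{n-2}2$ and $0\ne H\in\mathcal H_d$ is divergence free, then
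$\int_{\R^n}|\partial H|^2\theta U^2dy>0$. This is the divergence free case of
the positivity of the quadratic form in the appendix of \cite{KMS}.
\end{itemize}

We now prove Theorem \ref{t1}. The main task is an upper bound for solutions of
(\ref{sub}). Suppose that $u_i$ solves (\ref{sub}) with $\tau=\tau_i$, and that
$u_i(x_i)=\max u_i\to\infty$, $x_i\to x_\infty$. We pass to subsequences freely
and often omit the index $i$.

Put $N=n^2$. By \cite[Theorem 5.1]{LP} there are metrics $g_i$ conformal to $g$,
with conformal factor $1+O(|x|^2)$ at $x_i$, such that in $g_i$-normal
coordinates on a fixed ball $|x|<2r_0$,
\[
g_i=\exp(h_i),\qquad h_i(x)x=0,\qquad\tr h_i=O(|x|^N).
\]
The construction involves finitely many derivatives of the curvature, so we may
assume that $g_i\to g_\infty$ and $h_i\to h_\infty$ smoothly. A bar denotes the
Euclidean mean over coordinate spheres about $0$. We have
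$R_{g_i}=\partial_a\partial_bh_{ab}+O(|h||\partial^2h|+|\partial h|^2+|x|^{N-2})$
and $x^a\partial_bh_{ab}=-\tr h$. The divergence theorem and the Riccati equation
along radial geodesics therefore give, with $r=|x|$,
\begin{equation}\label{curv}
\begin{gathered}
r^2|Ric_{g_i}|\le C\omega,\qquad
r^2|\overline{R_{g_i}}|+r^2|Ric_{g_i}(\partial_r,\partial_r)|\le C\omega^2,\\
\text{where}\quad\omega(r):=r^n+\sum_{j\le2}r^j\max_{|x|=r}|\partial^jh_i|.
\end{gathered}
\end{equation}
Since $g_i^{ab}x^b=x^a$, every smooth function $\varphi$ satisfies
\begin{equation}\label{lap}
\overline{\Delta_{g_i}\varphi}=\Delta\bar\varphi+O(r^{N-1})\overline{|\nabla\varphi|}.
\end{equation}

The metric $\hat g=u_i(x_i)^{-\tau}u_i^{4/(n-2)}g$ satisfies
\[
f(\lambda(A_{\hat g}))=\tfrac n2\Psi,\qquad\Psi:=(u_i(x_i)/u_i)^\tau\ge1.
\]
Write $\hat g=u^{4/(n-2)}\tilde g$ with $\tilde g=\delta^{-2}g_i$, where
$\delta\to0$ is chosen so that $u(x_i)=U(0)$. Use the coordinates $y=x/\delta$,
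and let $B_R=\{|y|<R\}$. Then $\nabla u(0)=0$. By (A) and (B),
$u+|\nabla u|\le C$ on $(M,\tilde g)$, $\tau\to0$, and
\begin{equation}\label{conv}
u\to U,\qquad\Psi-1=\tau\big(\log(U(0)/U)+o(1)\big)
\qquad\text{in }C^\infty_{loc}(\R^n).
\end{equation}

Fix a noninteger $\gamma\in(0,\frac{n-2}2)$, and let $d$ be its integer part.
Let $H_i^{(m)}$ be the Taylor term of $h_i$ of degree $m$, and set
\[
\epsilon=\delta^\gamma+\sum_{m=2}^d\delta^m|H_i^{(m)}|,\qquad
\rho=1+\operatorname{dist}_{\tilde g}(\cdot,x_i).
\]
By Taylor's formula, $|\partial_y^j(h_i(\delta y))|\le C_j\epsilon\rho^{\gamma-j}$.

Let $L=-\Delta_{\tilde g}+\frac{n-2}{4(n-1)}R_{\tilde g}$. Since $R_g>0$, it has
an inverse $\cG$, whose kernel satisfies $G\asymp\operatorname{dist}^{2-n}$ and
$|\nabla G|\le C\operatorname{dist}^{1-n}$, uniformly in $i$. In particular
$\cG(\rho^{\gamma-n})\le C\rho^{\gamma+2-n}$. Integrals over $M$ are taken with
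respect to $\tilde g$.

Let $\chi$ be a radial cutoff, equal to $1$ for $|x|\le r_0$ and supported in
$|x|<2r_0$. Put
\[
U_*=\chi U,\quad Z_*=\chi Z,\quad V=c_npU_*^{p-1},\quad v=u-U_*,\quad
E=c_nU_*^p-LU_*.
\]
By (\ref{curv}), and since $\epsilon\rho^\gamma\ge c$ where $\chi\ne1$,
\begin{equation}\label{E}
|E|+|(L-V)Z_*|\le C\min(1,\epsilon\rho^\gamma)\rho^{-n},\qquad
|\bar E|\le C\epsilon^2\rho^{2\gamma-n}.
\end{equation}
Let $\Phi=(\sigma_1-f)(\lambda(A_{\hat g}))\ge0$. From
$Lu=\frac{n-2}2\sigma_1(\lambda(A_{\hat g}))u^p$ we obtain
\begin{equation}\label{S}
\begin{gathered}
(L-V)v=S+E,\\
S:=c_n(\Psi-1)u^p+\tfrac{n-2}2\Phi u^p+c_n\big(u^p-U_*^p-pU_*^{p-1}v\big).
\end{gathered}
\end{equation}
All three terms of $S$ are nonnegative on the whole of $M$. Set
$\cM=\int_MS\rho^{2-n}$. By (\ref{conv}), $\tau\le C\cM$.

\head{Step 1.} {\it We have $v=O(\epsilon+\cM)$ in $C^\infty_{loc}$, and
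$v=v_1+v_2$ on $M$, where for $R\ge1$}
\begin{equation}\label{split}
|v_1|\le C(\epsilon+\cM)\rho^{\gamma+2-n},\quad v_2\ge0,\quad
\int_{\rho\le R}v_2\le C\cM R^n,\quad\bar v_2\big|_{|y|=R}\le C\cM.
\end{equation}

Let $V_1=V1_{\{\rho>R_0\}}$. As $V\le C\rho^{-4}$, we have $\cG V_1\le C/R_0$.
Also
\[
G(x,y)G(y,z)\le CG(x,z)\big(G(x,y)+G(y,z)\big).
\]
So for a large fixed $R_0$ the Neumann series gives an inverse $\cG_1$ of
$L-V_1$, with kernel between $0$ and $2G$. Put $v_2=\cG_1S$ and
$v_1=\cG_1((V-V_1)v+E)$. The mean of $G(\cdot,z)$ over a ball or coordinate
sphere about $x_i$ of radius at least $1$ is at most $C\rho(z)^{2-n}$. This gives
the bounds for $v_2$. With $b=\sup_{\rho\le R_0}|v|$, (\ref{E}) gives
$|v_1|\le C(b+\epsilon)\rho^{\gamma+2-n}$.

Evaluate the fully nonlinear operator, with background $\tilde g$, at $u$ and at
$U$, and subtract. By (\ref{conv}), on each $B_R$ the function $v$ solves a linear
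uniformly elliptic equation with smoothly convergent coefficients and right side
$O(\epsilon+\tau)$. Interior estimates and the $L^1$ bounds just obtained give
$v=O(b+\epsilon+\cM)$ in $C^\infty_{loc}$.

Suppose that $b/(\epsilon+\cM)\to\infty$. Then $v/b$ converges to some
$\phi\not\equiv0$ with
\[
-\Delta\phi=c_npU^{p-1}\phi,\qquad|\phi|\le C\rho^{\gamma+2-n},\qquad
\phi(0)=0,\quad\nabla\phi(0)=0.
\]
On the punctured sphere, $\phi/U$ is in the kernel of $\Delta_{\mathbb S^n}+n$.
Its singularity is removable because $\gamma<n-2$. So it is a first spherical
harmonic which vanishes at a point together with its gradient, and hence is zero.
This contradiction shows that $b\le C(\epsilon+\cM)$.

\head{Step 2.} $\cM\le C\epsilon^2$.

\medskip
Let $\tilde Z=\cG(VZ_*)$. By (\ref{E}) and $|VZ_*|\le C\rho^{-n-2}$,
\[
|Z_*-\tilde Z|\le C\min(1,\epsilon\rho^\gamma)\rho^{2-n}.
\]
The gradient bound for $G$ gives
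$\tilde Z=G(\cdot,x_i)\int VZ_*+O(\rho^{1-n})$ outside $B_2$, and
$\int VZ_*\to\int_{\R^n}(-\Delta Z)>0$. Since $\tilde Z\to Z$ locally uniformly
and $Z>0$ for $|y|>1$, it follows that
\begin{equation}\label{pos}
\tilde Z\ge c\rho^{2-n}\qquad\text{on }M\setminus B_2.
\end{equation}
Multiplying (\ref{S}) by $\tilde Z$ and integrating, we find
\begin{equation}\label{test}
\int_MS\tilde Z=\int_M(Vv+E)(Z_*-\tilde Z)-\int_MEZ_*.
\end{equation}
On the right, $v_2$ contributes at most
$C\cM\sum_{j\ge0}4^{-j}\min(1,\epsilon2^{j\gamma})=o(\cM)$. For the other terms
use (\ref{split}) and (\ref{E}), integrating $EZ_*$ over spheres first. Thus the
right side is $o(\cM)+O(\epsilon^2)$, and its part outside $B_R$ is
\begin{equation}\label{tail}
o(\cM)+O(\epsilon^2R^{2\gamma+2-n}).
\end{equation}

The functions $\theta$ and $\log(U(0)/U)$ increase with $|y|$, and
$\int\theta\,dv_0=0$. Hence
\begin{equation}\label{log}
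\int_{B_R}\log(U(0)/U)\,U^pZ\,dy>0\qquad\text{for all large }R.
\end{equation}
Fix such an $R$. The function $\sigma_1-f$ vanishes to second order at
$\frac12{\bf e}$. So on $B_R$ the last two terms of $S$ are at most
$C(\|v\|_{C^2(B_R)}+\epsilon)^2$, which is $o(\cM)+O(\epsilon^2)$ by Step 1 and
(\ref{conv}). Now (\ref{conv}), (\ref{pos}) and (\ref{log}) give
\[
\int_MS\tilde Z\ge c\tau+c\int_{M\setminus B_R}S\rho^{2-n}-o(\cM)-C\epsilon^2
\ge c'\cM-o(\cM)-C'\epsilon^2.
\]
Comparison with (\ref{test}) proves Step 2.

\medskip
The next two steps use a lemma on polynomial perturbations of the flat metric.
It is proved after Step 5. Given $u_0>0$, $\phi$ and $H$, put
\begin{equation}\label{gs}
g_s=(u_0+s\phi)^{\frac4{n-2}}\exp(sH),\qquad
P=\frac d{ds}\Big|_{s=0}g_s^{-1}\mathring A_{g_s}.
\end{equation}

\begin{lem}\label{l1}
Let $0\ne H\in\mathcal H_d$ with $d\le\frac{n-2}2$.

(i) If $u_0=|y|^{2-n}$, there is no distribution $\phi$ on an annulus about $0$
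for which $P=0$.

(ii) Let $u_0=U$ and $d<\gamma<\frac{n-2}2$. Assume that $\phi$ is smooth,
$|\partial^j\phi|\le C_j(1+|y|)^{\gamma+2-n-j}$ for all $j$, and
$\frac d{ds}|_{s=0}R_{g_s}=0$. Put
\[
I_1=\int\langle P,y\cdot\partial H\rangle\,dv_0,\qquad
I_2=\int|P|^2\theta\,dv_0\in(-\infty,\infty].
\]
Let $\kappa\ge0$, with the convention $0\cdot\infty=0$. Then
$I_1+2\kappa I_2>0$ if $n\le24$, or if $n\le26$ and $\kappa\ge1$, or if $d\le3$.
\end{lem}

\head{Step 3.} {\it If (a) or (b) holds, or if $\gamma<4$, then
$\epsilon\le C\delta^\gamma$.}

\medskip
Otherwise $\delta^\gamma=o(\epsilon)$ along a subsequence. Then
$h_i(\delta y)/\epsilon\to H\in\mathcal H_d\setminus\{0\}$ and
$v/\epsilon\to\phi$ in $C^\infty_{loc}$. Expand the conformal Laplacian of
$\exp(sH)$ as $-\Delta+sL_1+s^2L_2+\cdots$. The $L_j$ are symmetric with respect
to $dy$. By Steps 1 and 2,
\[
-\Delta\phi=c_npU^{p-1}\phi-L_1U,\qquad|\phi|\le C\rho^{\gamma+2-n}.
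\]
With interior estimates, this gives the hypotheses of Lemma \ref{l1}(ii). We have
$\sigma_1(\lambda(A_{g_s}))=\frac n2+s^2\ddot\sigma+O(s^3)$, where
\[
\tfrac{n-2}2\ddot\sigma U^p=L_1\phi+L_2U-\tfrac12c_np(p-1)U^{p-2}\phi^2.
\]

Divide (\ref{test}) by $\epsilon^2$. Locally $(Vv+E)/\epsilon\to-\Delta\phi$ and
$(Z_*-\tilde Z)/\epsilon\to Z_1$, where $-\Delta Z_1=L_1Z$ and
$|Z_1|\le C\rho^{\gamma+2-n}$. The part of $E$ which is linear in $h_i$
contributes $O(\delta^N)$ to $\int_{B_R}EZ_*$. By (\ref{tail}), the right side
therefore tends to
\[
\int(-Z_1\Delta\phi+ZL_2U)\,dy=\int Z(L_1\phi+L_2U)\,dy.
\]
The boundary terms in this integration by parts are $O(R^{2\gamma+2-n})$.
On the left side, (\ref{pos}) and (\ref{log}) allow us to discard
$M\setminus B_R$ and the first term of $S$. Also
$\Phi/\epsilon^2\to\frac{\kappa_f}{n-1}|P|^2$ locally. Letting $i\to\infty$ and
then $R\to\infty$, we get
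\begin{equation}\label{ineq}
\frac{\kappa_f}{n-1}I_2\le\int\ddot\sigma\,\theta\,dv_0.
\end{equation}

By the Bianchi identity, the tensor
$\mathring A_{g_s}-\frac{n-1}n(\sigma_1-\frac n2)g_s$ is divergence free.
Contract it with $X=y\cdot\partial$ and apply the divergence theorem on $B_R$.
The trace-free part of $g_s^{-1}\mathcal L_Xg_s$ is $s\,y\cdot\partial H+O(s^2)$,
and $\dv_{g_0}X=-n\theta$. The coefficient of $s^2$ is therefore
\[
\int_{B_R}\big(\tfrac12\langle P,y\cdot\partial H\rangle
+(n-1)\ddot\sigma\theta\big)\,dv_0=O(R^{2\gamma+2-n}).
\]
So (\ref{ineq}) says that $I_1+2\kappa_fI_2\le0$, contrary to Lemma \ref{l1}.

\head{Step 4.} {\it If $\epsilon\le C\delta^\gamma$ and
$n(\mu_\Gamma-1)<2\gamma(\mu_\Gamma+1)$, then $(M,g)$ is conformally
diffeomorphic to the round sphere.}

\medskip
Since $2\gamma<n-2$, we can fix $\mu$ with
\begin{equation}\label{mu}
\max(1,\mu_\Gamma)<\mu<n-1,\qquad n(\mu-1)<2\gamma(\mu+1).
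\end{equation}
Then $\mu-1<2\gamma$. Put $\vartheta=\frac\mu{n-1}$. Let $\lambda_1$ be the least
entry of some $\lambda\in\Gamma$. Averaging over permutations of the other
entries gives $\lambda_1\ge-\frac{\mu_\Gamma}{n-1}(\sigma_1-\lambda_1)$.
Consequently $|\lambda|\le C\sigma_1$, and
\begin{equation}\label{cone}
(1-\vartheta)\lambda_1+\vartheta\sigma_1(\lambda)\ge c|\lambda|.
\end{equation}

We return to the metric $g_i$ and the coordinates $x$. Put
$w=2\delta^2u^{-2/(n-2)}$ and $\varphi=w/r^2$. For $u=U$ this would give
$w=\delta^2+r^2$. Let $G_\infty=r^{2-n}(1+z)$, with $z\to0$ at $0$, be the Green
function of the conformal Laplacian of $g_\infty$ with pole $x_\infty$. Since
$u\ge\cG(1_{B_R}Lu)$ for every $R$, (\ref{conv}) implies
\begin{equation}\label{up}
\varphi\le C\quad\text{for }\delta\le r\le r_0,\qquad
\limsup_{i\to\infty}\varphi\le(1+z)^{-\frac2{n-2}},
\end{equation}
the latter locally uniformly away from $0$.

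The tensor
\[
\cB:=wA_{\hat g}=\nabla^2w-\frac{|\nabla w|^2}{2w}g_i+wA_{g_i}
\]
has its eigenvalues in $\Gamma$. By (\ref{cone}),
\begin{align*}
c|\cB|&\le(1-\vartheta)\cB(\partial_r,\partial_r)+\vartheta\tr\cB\\
&=r^2\big((1-\vartheta)\varphi_{rr}+\vartheta\Delta_{g_i}\varphi\big)
+2(1-\mu)r\varphi_r-\frac{1+\mu}2r^2\frac{|\nabla\varphi|^2}\varphi+\beta\varphi,
\end{align*}
where
$\beta=r^2((1-\vartheta)A_{g_i}(\partial_r,\partial_r)+\vartheta\tr A_{g_i})
+\vartheta(\Delta_{g_i}r^2-2n)$. By (\ref{curv}), $|\beta|\le C\omega$ and
$|\bar\beta|\le C\omega^2$. The $L^1$ Poincar\'e inequality on spheres gives
\[
\overline{\beta\varphi}\le C\omega^2\bar\varphi+C\omega r\overline{|\nabla\varphi|}.
\]
The last term, and the error in (\ref{lap}), are absorbed by means of
$\overline{|\nabla\varphi|^2/\varphi}\ge\overline{|\nabla\varphi|}^{\,2}/\bar\varphi$.
Taking means and using $\varphi\le C$, we arrive at
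\begin{equation}\label{ode}
(r^{2-\mu}\bar\varphi')'\ge r^{-\mu}\big(c\overline{|\cB|}-C\omega^2\big),
\qquad\delta\le r\le r_0.
\end{equation}
In this range $\omega\le Cr^\gamma$, because $\epsilon\le C\delta^\gamma$.

We obtain initial data for (\ref{ode}) near $r_1=\delta y_1$, where
$y_1=\delta^{-2\gamma/n}$. Averaging (\ref{S}) in the coordinates $y$ gives
$-\Delta\bar v=V\bar v+F$ and $\bar v(0)=0$, where
\[
|F|\le\bar S+|\bar E|+C\epsilon\rho^{\gamma-2}\overline{|v|}+C\delta^N|y|^{N-1}.
\]
By Steps 1 and 2, (\ref{E}) and $r_1\le\delta^{2/n}$, we have
$\int_0^{2y_1}t|F(t)|\,dt\le C\epsilon^2$. Moreover
$|\bar v(R)|\le\int_0^Rt(V|\bar v|+|F|)\,dt$ and $\int_0^\infty tV\,dt\le C$.
Gronwall's inequality gives $|\bar v|\le C\epsilon^2$ for $|y|\le2y_1$.
Since $\epsilon^2\le Cy_1^{-n}$, on $y_1\le|y|\le2y_1$ we have
\[
|v_1|/U\le Cy_1^{-1},\qquad(|\bar v|+\bar v_2)/U\le Cy_1^{-2}.
\]
As $v_2\ge0$, we may expand there
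\[
\varphi=(1+|y|^{-2})\Big(1+\frac vU\Big)^{-\frac2{n-2}}
=(1+|y|^{-2})\Big(1-\frac2{n-2}\frac vU+O\Big(\frac{v_1^2}{U^2}+\frac{v_2}U\Big)\Big).
\]
Hence $\bar\varphi=1+O(y_1^{-2})$ on $[r_1,2r_1]$. By (\ref{mu}),
$y_1^{-2}=o(r_1^{\mu-1})$. The mean value theorem gives $r_2\in[r_1,2r_1]$ with
$\bar\varphi(r_2)\to1$ and $r_2^{2-\mu}\bar\varphi'(r_2)\to0$.

If $h_\infty$ has a nonzero Taylor term of degree at most $\frac{n-2}2$, let $m$
be the least such degree. Otherwise let $m=\frac{n-2}2+\frac14$. In both cases
$\gamma<m<n-2$ and $\lim_i\omega(r)\le Cr^m$. Integrate (\ref{ode}) twice from
$r_2$. Since $r^{2\gamma-\mu}$ is integrable at $0$, dominated convergence gives,
locally uniformly in $r\in(0,r_0]$ as $i\to\infty$,
\begin{equation}\label{low}
\bar\varphi(r)\ge1-Cr^{2m}-o(1)+cr^{-n}\int_{r/4<|x|<r/2}|\cB|\,dx.
\end{equation}
The conformal Laplacian of $g_\infty$ applied to $r^{2-n}$ is $O(r^{m-n})$, so
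$|\partial^jz|\le C_jr^{m-j}$. Then (\ref{curv}) and (\ref{lap}) give
$\Delta(r^{2-n}\bar z)=O(r^{2m-n})$. Thus, for some constant $z_0$,
\begin{equation}\label{z}
\bar z=z_0r^{n-2}+O(r^{2m}|\log r|),\qquad
\overline{(1+z)^{-\frac2{n-2}}}=1-\tfrac2{n-2}\bar z+O(r^{2m}).
\end{equation}

\head{Case 1.} $m\le\frac{n-2}2$.
By (\ref{up}), (\ref{low}) and (\ref{z}), as $r\to0$,
\[
\limsup_i r^{-n}\!\!\int_{\frac r4<|x|<\frac r2}\!|\cB|=o(r^m),\qquad
\limsup_i r^{-n}\!\!\int_{\frac r4<|x|<\frac r2}\!|\varphi-1|=O(r^m).
\]
Let $r\to0$, take $i=i(r)$ large, and dilate the annulus to
$\{\frac14<|x|<\frac12\}$. The metric becomes
$\exp(r^mH_\infty^{(m)}+o(r^m))$, with error in $C^\infty$. The function
$r^{-2}w(rx)$ equals $|x|^2+r^m\dot w_r$, with $\dot w_r$ bounded in $L^1$.
The trace-free part of $\cB$ is that of $\nabla^2w+wA_{g_i}$, which is linear in
$w$. We may therefore divide it by $r^m$ and pass to the limit in distributions.
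This gives $P=0$ in (\ref{gs}) for $u_0=|x|^{2-n}$, $H=H^{(m)}_\infty$ and some
distribution $\phi$. By Lemma \ref{l1}(i), Case 1 does not occur.

\head{Case 2.} $m>\frac{n-2}2$.
Now (\ref{up}), (\ref{low}) and (\ref{z}) give $z_0\le0$. In the coordinates
$\xi=x/|x|^2$, the scalar flat metric $G_\infty^{4/(n-2)}g_\infty$ has the form
$(1+z)^{4/(n-2)}\exp(h^*)$, with $h^*\xi=0$ and $\tr h^*=O(|\xi|^{-N})$.
It is asymptotically flat of order $m$, and its mass integrand is
$-\frac{4(n-1)}{n-2}\partial_{|\xi|}z+O(|\xi|^{-2m-1})$. Its mass is thus a
positive multiple of $z_0$. By (C) the metric is Euclidean, which proves Step 4.

\head{Step 5.} {\it Conclusion.}

\medskip
We may assume that $(M,g)$ is not conformally the round sphere. If
$\mu_\Gamma=n-1$, convexity and symmetry give $\Gamma=\Gamma_1$. Then $f$ is
concave and positive on each hyperplane $\sigma_1=\text{const}>0$, so
$f=\sigma_1$ and $\kappa_f=0$. By (D), we may thus assume $\mu_\Gamma<n-1$ in
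cases (a) and (b). Taking $\gamma$ close to $\frac{n-2}2$, Steps 3 and 4 exclude
blow-up.

In cases (c) and (d) we may assume $n\ge25$, and we take $\gamma<4$ close to $4$.
Step 3 applies. In case (c), Step 4 excludes blow-up. In case (d), Step 3 gives
$h_\infty=O(|x|^4)$, so $W_g$ and $\nabla W_g$ vanish at $x_\infty$, a
contradiction.

Hence the solutions of (\ref{sub}) are bounded above, uniformly for
$\tau\in[0,\tau_0]$. The same is true for $\tau=\tau_0$ and $f$ replaced by
$f_t$, uniformly in $t$, since otherwise (A) would produce an entire solution
forbidden by (B). At a maximum point of $u$ we have
$\frac n2u^{-\tau}\ge u^{-4/(n-2)}f_t(\lambda(A_g))$, so $\max u\ge c$.
By (A), $\log u$ is bounded in every $C^m$ along both homotopies. In particular
the asserted estimates hold.

As in \cite{LL1,LN2}, these bounds show that the degree of \cite{L1}, on a
bounded open set of admissible positive $C^{4,\alpha}$ functions containing all
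solutions, is defined and constant along the two homotopies. At $t=0$,
$\tau=\tau_0$ the equation is the subcritical Yamabe equation, whose positive
solutions have total degree $-1$ \cite{S}. So (\ref{sub}) has a solution for
$\tau=0$. It is smooth, and a constant multiple of it solves (\ref{eq}).
This proves Theorem \ref{t1}, given Lemma \ref{l1}.

\medskip
It remains to prove Lemma \ref{l1}. Put $t=\log|y|$, so that $\theta=\tanh t$,
and define
\[
K_j[\zeta]=\int_\R\zeta^2\,\theta\cosh^{-j}t\,dt.
\]
By an exponential sum we mean a finite real combination of functions $e^{mt}$
with positive integer exponents $m$.

\begin{lem}\label{l2}
Let $\zeta\ne0$ be an exponential sum with exponents less than $j/2$. Then
$K_j[\zeta]>0$ if $\zeta$ has only one term, or if $j\le24$ and the exponents are
at least $3$ and all have the same parity.
\end{lem}

\noindent{\bf Proof.}
For $|s|<j$ we have, with ${\rm B}$ the Beta function,
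\[
k_j(s):=\int e^{st}\theta\cosh^{-j}t\,dt
=\frac sj2^{j-1}{\rm B}\Big(\frac{j+s}2,\frac{j-s}2\Big).
\]
This settles the case of one term. For $j<24$, the ratio $k_j(s)/k_{24}(s)$ is a
positive constant times
${\rm B}(\frac{j+s}2,\frac{24-j}2){\rm B}(\frac{j-s}2,\frac{24-j}2)$.
By Euler's integral it equals $\int e^{sc}d\nu(c)$ for a positive measure $\nu$.
So $K_j[\zeta]=\int K_{24}[\zeta(\cdot+c)]\,d\nu(c)$, and we may assume $j=24$.

With $z=\frac{1-\theta}2$, odd and even exponents lead respectively to
\[
\int_0^1(1-2z)\pi(z)^2(1-z)^{14}dz,\qquad
\int_0^1(1-2z)\pi(z)^2z(1-z)^{15}dz,
\]
where $\pi\ne0$ is a polynomial of degree at most $4$, respectively $3$.
By Gauss quadrature it suffices that the orthogonal polynomial of degree $5$,
respectively $4$, has all its zeros below $\frac12$. The first of these is
$(1-z)^5\sum_k\binom5k\binom{19}k(\frac{-z}{1-z})^k$. For $\frac z{1-z}=1+s$ the
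sum equals
\[
-(322+6365s+27360s^2+48450s^3+38760s^4+11628s^5),
\]
which has no zero $s\ge0$. The second Jacobi polynomial is the derivative of the
first, so Rolle's theorem applies. \hfill$\square$

\medskip
We shall also use two formulas obtained by integration by parts:
\begin{align}
K_j[\zeta'-c\theta\zeta]&=K_j[\zeta']+c(c-j)K_j[\zeta]+c(j+2-c)K_{j+2}[\zeta],
\label{i1}\\
(j+1)(j+2)K_{j+2}[\zeta]&=j^2K_j[\zeta]-\int(\zeta^2)''\theta\cosh^{-j}t\,dt.
\label{i2}
\end{align}

\noindent{\bf Proof of Lemma \ref{l1}.}
Since $H\ne0$, we have $d\ge2$ and $n\ge6$. Let $g_S$ be the round metric on
$\mathbb S^{n-1}$. To first order in $s$,
\[
g_s=(a+s\dot a)^{-2}\big(dt^2+g_S\exp(sH)\big),
\]
where $a=e^t$ in (i) and $a=\cosh t$ in (ii). In both cases $a''=a$.

The trace-free symmetric $2$-tensors on $\mathbb S^{n-1}$ decompose into pairwise
inequivalent irreducible $O(n)$-modules. Their elements $T$ are of three types:
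\begin{itemize}
\item[I.] $\dv T=0$ and $(-\Delta_{g_S}+2)T=\Lambda T$.
\item[II.] $T$ is the Lie derivative of $g_S$ along a divergence free eigenfield.
Here $\dv T\ne0$.
\item[III.] $T$ is the trace-free Hessian of a spherical harmonic $Y$ of degree
$l\ge2$, with $\|Y\|_{L^2}=1$. Put $\Lambda=l(l+n-2)$, $\ell=\frac\Lambda{n-1}$
and $b=(n-2)(\ell-1)$. Then $\dv T=-b\,dY$ and $\|T\|_{L^2}^2=b\Lambda$.
\end{itemize}
Thus $H$ is a finite orthogonal sum of terms $q(t)T$, with $q$ an exponential
sum. Each $e^{mt}T$ which occurs is itself in $\mathcal H_d$. The antipodal map
shows that the exponents of each $q$ have one parity.

We need lower bounds for these exponents. In type I the Euclidean Laplacian of
$e^{mt}T$ is $(m(m+n-2)-\Lambda)e^{(m-2)t}T$. Hence $\Lambda=l(l+n-2)$, where
$l\ge2$ is the least exponent for which $e^{lt}T$ is a polynomial, and
$m\in\{l,l+2,\dots\}$. For $H\in\mathcal H_2$, the identities
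$(\Delta H)y=-2\dv H$ and $y\cdot\dv H=0$ force $\Delta H=0$ and $\dv H=0$.
So $m\ge3$ in type II. In type III the double divergence $b\Lambda e^{(m-2)t}Y$
is a polynomial, so $m\in\{l+2,l+4,\dots\}$. In particular $m^2>\ell$.

We compute $P$ by linearizing the trace-free part of $a(\nabla^2a+aA)$ on the
cylinder. The variation of the Ricci endomorphism of $dt^2+g_S\exp(sH)$ has
$tt$-part $0$ and mixed part $\frac12\dv H'$. Its tangential part is
$-\frac12H''$ plus the variation on $\mathbb S^{n-1}$. For the three types the
latter is $q$ times
\[
\tfrac12\Lambda T,\qquad0,\qquad-\tfrac{n-3}2\ell T+b\ell Yg_S.
\]
In types I and II this gives, respectively,
\begin{align}
P&=\tfrac{a^2}{2(n-2)}\big(-q''+(n-2)\tfrac{a'}aq'+\Lambda q\big)T,\label{P1}\\
P&=\tfrac{a^2}{2(n-2)}\Big[\big(-q''+(n-2)\tfrac{a'}aq'\big)T
+q'(dt\otimes\dv T+\dv T\otimes dt)\Big].\label{P2}
\end{align}
In type III let $\psi(t)Y$ be the corresponding component of $\dot a$. Then
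\begin{gather*}
P=P_0Y\big(dt^2-\tfrac{g_S}{n-1}\big)+P_1(dt\otimes dY+dY\otimes dt)+P_2T,\\
\tfrac n{n-1}P_0/a=\psi''+(\ell-1)(\psi-\ell aq),\qquad
P_1/a=\psi'-\tfrac{\ell-1}2aq',\\
P_2/a=\psi+\tfrac12a'q'-\tfrac a{2(n-2)}\big(q''+(n-3)\ell q\big).
\end{gather*}
Eliminating $\psi$, we get
\begin{equation}\label{P3}
\frac n{n-1}\frac{P_0}a-\Big(\frac{P_1}a\Big)'-(\ell-1)\frac{P_2}a
=\frac{(n-1)(\ell-1)}{2(n-2)}\,a\,(q''-\ell q).
\end{equation}

If $a=e^t$ and $P=0$, then (\ref{P1}), (\ref{P2}) and (\ref{P3}) force $q=0$,
because $m(n-2-m)+\Lambda$, $m$ and $m^2-\ell$ are positive. This proves (i).

Now let $a=\cosh t$. By orthogonality, $I_1$ and $I_2$ are sums over the
components, which we treat one at a time. If a component of $P$ is not in
$L^2(dv_0)$, its $I_2$ is $+\infty$. So in computing $I_2$ we assume that it is
in $L^2$, which makes all the integrals below converge. When $d\le3$, type III is
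absent and all the sums below have one term, so Lemma \ref{l2} applies for every
$n$. In types I and II we normalize $\|T\|_{L^2}=1$.

\head{Type II.} By (\ref{P2}) and (\ref{i1}),
\[
4I_1=K_{n-2}[q'],\qquad
4(n-2)^2I_2=K_{n-4}[q'']+2\big(n-2+\|\dv T\|_{L^2}^2\big)K_{n-4}[q'].
\]
Both are positive by Lemma \ref{l2}.

\head{Type III.} The scalar curvature of $g_s$ is constant to first order. By the
Bianchi identity, $a^{-n}P$ is then divergence free on the cylinder. With
$\eta=a^{-n}P_0$ this means
\[
\Lambda a^{-n}P_1=\eta',\qquad b\Lambda a^{-n}P_2=\eta''-\ell\eta,
\]
and (\ref{P3}) becomes
\begin{equation}\label{eta}
\Lambda a^{n-2}\eta-(a^{n-2}\eta')'=\tfrac12\Lambda(\ell-1)(q''-\ell q).
\end{equation}
Since $|P|\le C(1+|y|)^{\gamma+2}$, $\eta$ tends to $0$ at $\pm\infty$. By the
maximum principle, (\ref{eta}) determines $\eta$. In particular harmonics with
$q=0$ contribute nothing to $P$. Neither do harmonics of degree $0$ or $1$, for
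which the divergence equations read $\eta'=0$ or $\eta''=\eta$.

For $\eta=a^{3-n}e^{jt}$, the left side of (\ref{eta}) is
\[
\tfrac12\big(\Lambda+(j+1)(n-3-j)\big)e^{(j+1)t}
+\tfrac12\big(\Lambda-(j-1)(j+n-3)\big)e^{(j-1)t}.
\]
The first coefficient is positive for $0\le j<d$, and the second vanishes for
$j=l+1$. Solving a triangular system, we find $\eta=a^{3-n}\zeta$, where
$\zeta\ne0$ is an exponential sum with exponents in
$\{l+1,l+3,\dots\}\cap[3,d-1]$. Put $\Lambda_1=\Lambda+n-3$. We have
$I_1=\int(\eta''-\ell\eta)q'=-\int\eta'(q''-\ell q)$. By (\ref{eta}) and
(\ref{i1}),
\begin{align*}
\tfrac{\Lambda(\ell-1)}{n-2}I_1&=\int\theta a^{n-2}(\eta'^2+\Lambda\eta^2)\\
&=K_{n-4}[\zeta']+\Lambda_1K_{n-4}[\zeta]+(n-3)K_{n-2}[\zeta].
\end{align*}
Next let $K=K_{n-6}$ and $\varrho=\frac{\Lambda_1}{n-5}$. Integrating by parts,
then using (\ref{i1}) repeatedly, and finally using (\ref{i2}), we obtain
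\begin{align*}
b\Lambda I_2&=\int\theta a^n\big(nb\ell\eta^2+2b\eta'^2+(\eta''-\ell\eta)^2\big)\\
&=\int\theta a^n\Big(\eta''^2+2(\Lambda-n+2)\eta'^2
+\Lambda\big(\Lambda-2n+(n-2)a^{-2}\big)\eta^2\Big)\\
&=K[\zeta'']+2(\Lambda_1+n-4)K[\zeta']+\Lambda_1(\Lambda_1+2n-12)K[\zeta]
-(n-4)\Lambda_1K_{n-4}[\zeta]\\
&=K[\zeta''+\varrho\zeta]+(n-4)(1+\varrho)\big(2K[\zeta']+(n-6)\varrho K[\zeta]\big).
\end{align*}
By Lemma \ref{l2}, $I_1>0$ and $I_2>0$.

\head{Type I.} By (\ref{P1}),
\[
4I_1=K_{n-2}[q']+\Lambda K_{n-2}[q],\qquad4(n-2)^2I_2=K_{n-2}[\xi],
\]
where $\xi=a(-q''+(n-2)\theta q'+\Lambda q)$. This is a nonzero exponential sum
with exponents in $\{l+1,l+3,\dots\}$, since the coefficient of $e^{(l-1)t}$
vanishes. Lemma \ref{l2} gives $I_2>0$. It also gives $I_1>0$ if $l\ge3$ or
$d\le3$. If $n\le24$, then $I_1>0$ by (D), because $qT$ is divergence free and
$4I_1=\int|\partial(qT)|^2\theta U^2dy$.

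It remains to show that $I_1+2I_2>0$ for $l=2$ and $n=25,26$. Put
$J=\frac{n-2}2$ and $z=e^{2t}$, so that $q$ lies in the span of $z,\dots,z^5$.
Define
\[
\cA q=(1+z^{-1})(-q''+2J\theta q'+2nq),\qquad
\langle q_1,q_2\rangle=\int q_1q_2\frac z{1+z}a^{-2J}dt,
\]
where primes still denote $t$-derivatives. Then
\begin{equation}\label{Q}
32J^2(I_1+2I_2)=8J\langle q',\cA q\rangle+\langle(z-1)\cA q,\cA q\rangle.
\end{equation}
The operator $\cA$ is symmetric. Its eigenfunctions are
$\pi_k=z\,{}_2F_1(-k,k+2-J;-2J;1+z)$, with eigenvalues $4(k+2)(J-k)$.
The recurrence for Jacobi polynomials reads
\begin{gather*}
(1+z)\pi_k=-\alpha_k\pi_{k+1}+(\alpha_k+\beta_k)\pi_k-\beta_k\pi_{k-1},\\
\alpha_k=\frac{(2J-k)(J-2-k)}{(J-2-2k)(J-3-2k)},\qquad
\beta_k=\frac{k(J+2+k)}{(J-1-2k)(J-2-2k)}.
\end{gather*}
So $\nu_k=\langle\pi_k,\pi_k\rangle$ satisfies
$\nu_k=\nu_{k-1}\beta_k/\alpha_{k-1}$. Comparing degrees gives
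$\langle\pi_k',\pi_i\rangle=0$ for $i>k$, and
$\langle\pi_k',\pi_k\rangle=(2k+2)\nu_k$. Integration by parts gives
\[
\langle\pi_k',\pi_i\rangle+\langle\pi_k,\pi_i'\rangle
=2J\langle\pi_k,\pi_i\rangle-2(2J+1)\big\langle\pi_k,\tfrac{\pi_i}{1+z}\big\rangle.
\]
The last term is the same for all $i\le k$, since $\pi_i-\pi_0$ is divisible by
$1+z$. Evaluating it at $i=k$, we get
$\langle\pi_k',\pi_i\rangle=-2(J-2k-2)\nu_k$ for $i<k$.

Write $\cA q=\sum_{k=0}^4s_k\pi_k$. Then (\ref{Q}) equals
$\nu_0\sum Q_{ik}s_is_k$, where $Q$ is the symmetric rational matrix with
\begin{align*}
Q_{kk}&=\frac{\nu_k}{\nu_0}\Big(\frac{2J(2k+2)}{(k+2)(J-k)}+\alpha_k+\beta_k-2\Big),\\
Q_{ik}&=-\frac{\nu_k}{\nu_0}\Big(\frac{2J(J-2k-2)}{(k+2)(J-k)}
+\alpha_{k-1}\delta_{i,k-1}\Big),\qquad i<k.
\end{align*}
Rounded to the digits shown, the entries are
\[
\begin{array}{c|l|ccccc}
n&&k=0&1&2&3&4\\ \hline
&Q_{kk}&2.7059&0.4189&0.1684&0.1908&1.8997\\
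25&-Q_{k-1,k}&&0.6878&0.1361&0.0775&0.1842\\
&-Q_{ik},\ i\le k-2&&&0.0633&0.0178&0.0090\\ \hline
&Q_{kk}&2.666667&0.376082&0.132505&0.119455&0.514237\\
26&-Q_{k-1,k}&&0.662879&0.117495&0.055995&0.090849\\
&-Q_{ik},\ i\le k-2&&&0.057971&0.014932&0.006856
\end{array}
\]
For $n=25$ and ${\bf s}=(10,33,44,27,4)$, every entry of $Q{\bf s}$ exceeds
$0.1$. For $n=26$ and ${\bf s}=(1000,3494,5053,3498,746)$, every entry exceeds
$0.02$. In both cases rounding changes $Q{\bf s}$ by less than $0.007$ per entry.
The off-diagonal entries of $Q$ are negative, so
$\operatorname{diag}({\bf s})\,Q\operatorname{diag}({\bf s})$ is strictly
diagonally dominant, and $Q$ is positive definite. This completes the proof of
Lemma \ref{l1}, and with it that of Theorem \ref{t1}. \hfill$\square$

\end{document}
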